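\documentclass[a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{kor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\def\Adm{{\rm Adm}}
\def\inv{{\rm inv}}
\def\Fl{{\rm Fl}}
\def\Fp{\mathbb{F}_p}
\def\Z{\mathbb{Z}}
\def\tW{\widetilde{W}}
\def\Wa{W_{\rm aff}}

\begin{document}
\title{Affine Deligne--Lusztig varieties are acyclic modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the affine Deligne--Lusztig variety $X(\mu,b)_K$ has no higher cohomology with $p$-power torsion coefficients, for every reductive group, every parahoric level and all $\mu$ and $b$. In degree $0$ the argument gives a new proof of the description of the connected components. It combines generic $\sigma$-conjugacy classes of Iwahori double cosets with Smith theory. We also show that the moduli spaces of $p$-divisible groups, with or without a principal polarization, have simply connected components. In the last section we identify the $p$-adic \'etale cohomology of basic loci of Shimura varieties with that of $p$-arithmetic groups, and compute the fundamental group of the supersingular locus of the Siegel moduli space.
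\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a non-archimedean local field with uniformizer $\epsilon$ and residue field $\mathbb{F}_q$ of characteristic $p$. Let $L$ be the completion of its maximal unramified extension, $k$ the residue field of $L$, and $\sigma$ the Frobenius. Let $G$ be a connected reductive group over $F$. We fix a $\sigma$-stable Iwahori subgroup $I$ of $G(L)$ and a $\sigma$-stable parahoric subgroup $K\supseteq I$. Let $\tW$ be the Iwahori--Weyl group, $\Wa$ the affine Weyl group and $W$ the finite Weyl group. A conjugacy class of cocharacters of $G$ determines a dominant translation $t^{\mu}\in\tW$, and the admissible set $\Adm(\mu)$ consists of the elements lying below some $t^{v\mu}$, $v\in W$, in the Bruhat order. For $b\in G(L)$ let
$$X(\mu,b)_K=\{g\in G(L)/K\mid g^{-1}b\sigma(g)\in K\Adm(\mu)K\}.$$
We regard this affine Deligne--Lusztig variety as a perfect scheme over $k$. It is locally perfectly of finite type and of finite dimension \cite{HV}. If $K$ is hyperspecial, it is the closed variety $X_{\preceq\mu}(b)$ in the affine Grassmannian.

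These varieties parametrize the $p$-divisible groups or local shtukas in an isogeny class. They usually have infinitely many irreducible components, and one would like to know how these are glued together. Two kinds of answers are known. The set of connected components was determined in \cite{V1}, \cite{CKV}, \cite{Nie}, \cite{HZ} and other papers, and for all $p$-adic groups by Gleason, Lim and Xu \cite{GLX}. For basic $b$ and a short list of pairs $(G,\mu)$, the whole variety is a union of classical Deligne--Lusztig varieties, arranged according to the Bruhat--Tits building of the $\sigma$-centralizer $J_b$, see \cite{VW}, \cite{GHN}. In general there is no such description, compare \cite{CV}. We show that nevertheless every connected component has the same cohomology modulo $p$ as a building, namely that of a point.

\subsection{The vanishing theorem}
Let $\nu_b$ be the dominant Newton point of $b$. The Frobenius induces an automorphism $\sigma_0$ of the set of dominant coweights, and $\mu^{\diamond}$ denotes the average of the $\sigma_0$-orbit of $\mu$. The pair $(\mu,b)$ is called Hodge--Newton irreducible if $\mu^{\diamond}-\nu_b$ is a linear combination of all simple coroots with strictly positive coefficients.

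The connected components of $G(L)/K$ are indexed by the elements $\omega$ of $\tW/\Wa$. A superscript $\omega$ denotes the intersection with this component. We call $\omega$ \emph{compatible} with a subset $A$ of one $\Wa$-coset if $g^{-1}b\sigma(g)$ and $A$ have the same image in $\tW/\Wa$ for $g$ in the component $\omega$. Clearly $X(\mu,b)_K^{\omega}$ is empty unless $\omega$ is compatible with $\Adm(\mu)$.

\begin{thm}\label{main}
Let $X=X(\mu,b)_K$.
\begin{enumerate}
\item For all $i>0$ and $m>0$ we have $H^i_{\text{\rm \'et}}(X,\Z/p^m)=0$ and $H^i(X,\mathcal{O}_X)=0$.
\item If $(\mu,b)$ is Hodge--Newton irreducible and $\omega$ is compatible with $\Adm(\mu)$, then $X^{\omega}$ is non-empty and connected.
\end{enumerate}
\end{thm}

The new assertion is (1). Assertion (2) is the known description of the connected components. We do not use it, but obtain it as the degree $0$ case of our argument. The proof in \cite{GLX} goes through the generic fibers of moduli spaces of $p$-adic shtukas. Ours takes place over $k$ and is the same in equal and in mixed characteristic.

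\subsection{Generic $\sigma$-conjugacy classes}
For $w\in\tW$ let $X_w(b)=\{g\in G(L)/I\mid g^{-1}b\sigma(g)\in IwI\}$. Among the $\sigma$-conjugacy classes meeting $IwI$ there is a largest one, the generic class $[b_w]$. In her study of truncations of level $1$, Viehmann showed that
\begin{equation}\label{generic}
[b_w]=\max\{[y]\mid y\leq w\},
\end{equation}
see \cite{V2}, Corollary 5.6, and \cite{He2}, Sections 2 and 3 for general groups. Our starting point is that cohomology modulo $p$ only detects this class. Here $H^*_!$ is the version of compactly supported cohomology with coefficients in $\Fp$ defined in Section \ref{seccoh}.

\begin{thm}\label{invisible}
If $[b]\neq[b_w]$, then $H^*_!(X_w(b))=0$.
\end{thm}

This is a geometric counterpart of the reduction to minimal length elements in the $0$-Hecke algebra by He and Nie \cite{HN2}. For split groups it leads to a vanishing theorem for the closure of a single double coset.

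\begin{thm}\label{iwahori}
Let $G$ be split. Let $x\in\tW$ have the same Kottwitz point as $b$, and assume that $\nu_{b_x}-\nu_b$ involves all simple coroots with strictly positive coefficients. Then for every $\omega$ the variety $\bigcup_{w\leq x}X_w(b)^{\omega}$ is non-empty and connected, and its higher cohomology with coefficients in $\Fp$ vanishes.
\end{thm}

\subsection{Fundamental groups and basic loci}
For the moduli spaces of $p$-divisible groups without endomorphisms we can also treat all finite coverings.

\begin{thm}\label{pi1}
Let $G=GL_h$ or $GSp_h$, let $\mu$ be minuscule and $K$ hyperspecial. Then for every $b$, the connected components of $X(\mu,b)_K$ have no non-trivial connected finite \'etale covers.
\end{thm}

By Rapoport--Zink uniformization, a connected component $S^{\circ}$ of the basic locus of a Shimura variety is, up to perfection, the quotient of a component of $X(\mu,b)_K$ by a discrete subgroup $\Gamma$ of $J_b$. In Section \ref{secappl} we deduce that $H^*(S^{\circ},\Z/p^m)=H^*(\Gamma,\Z/p^m)$. For the supersingular locus of the Siegel moduli space of any genus we also obtain $\pi_1(S^{\circ})=\widehat{\Gamma}$.

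These results have limits. For $GU(1,2)$ at an inert prime the components of $X(\mu,b)_K$ are trees of Fermat curves \cite{VW}. Thus Theorem \ref{main} fails for coefficients prime to $p$, and Theorem \ref{pi1} fails for general groups. We do not determine the fundamental group in general, and we do not settle the question of \cite{V2} which non-generic classes meet a given truncation stratum.

\subsection{The method}
If $\mu$ is far above $\nu_b$, we use Theorem \ref{invisible} to show that enlarging $\mu$ does not change the cohomology. It is then the cohomology of components of the affine flag variety, which is trivial. For given $\mu$ we replace $b\sigma$ by its $n$-th power, where $n$ is a large power of $p$. This multiplies $\mu^{\diamond}-\nu_b$ by $n$. A variety with the same cohomology as the new one carries an action of $\Z/n$ whose fixed locus is the original variety, and Smith theory concludes the proof.

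The use of Smith theory to compare a group with a cyclic base change is due to Treumann and Venkatesh \cite{TV}, and for shtukas to Feng \cite{Feng}, who works with coefficients prime to the characteristic. Convolution of constant $\Fp$-sheaves on Schubert varieties and admissible loci was studied by Cass \cite{Ca1}, \cite{Ca2} in equal characteristic. Wang \cite{Wang} proved a vanishing theorem for compactified classical Deligne--Lusztig varieties of $GL_n$. The proof of Theorem \ref{pi1} is modelled on the use of nested Quot schemes in \cite{EL}.

\section{Cohomology modulo $p$}\label{seccoh}

\subsection{}
The affine flag variety $\Fl=G(L)/I$ is an increasing union of perfections of projective $k$-schemes, see \cite{Zhu2}, \cite{BS} for mixed characteristic. We write $\inv(x,y)\in\tW$ for the relative position of two points. As $\Fl$ is perfect, $\Phi=b\sigma$ defines an automorphism of $\Fl$ over $k$. It satisfies $\inv(\Phi x,\Phi y)=\sigma(\inv(x,y))$.

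A subset of $\Fl^n$ is bounded if it lies in a finite union of products of Schubert varieties. For a locally closed $X\subseteq\Fl^n$ let
$$H^i_!(X)=\varprojlim_T H^i_c(T,\Fp),$$
where $T$ runs through the bounded closed subsets of $X$. The terms are finite, so the limit is exact. In particular there is a long exact sequence for an open subset and its complement. For closed $X'\subseteq X\subseteq\Fl^n$ we write $H^i(X)=H^i_!(X)$ and $H^i(X,X')=H^i_!(X\setminus X')$. If $X$ is closed and locally perfectly of finite type, then $H^i(X)$ is the usual \'etale cohomology, because the sets $T$ interlace with the quasi-compact open subsets.

A closed $X$ is \emph{acyclic} if $H^0(X)=\Fp$ and $H^i(X)=0$ for $i>0$. For perfect proper $T$, Artin--Schreier theory gives
\begin{equation}\label{AS}
H^i(T,\mathcal{O}_T)=H^i(T,\Fp)\otimes k.
\end{equation}
Hence $\mathbb{P}^1$ is acyclic and $H^*_c(\mathbb{A}^1,\Fp)=0$.

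\subsection{}\label{fibers}
Let $f:X'\rightarrow X$ be a morphism of closed subsets such that inverse images of bounded sets are bounded. If all fibers over $X(k)$ are acyclic, then $H^*(X)\rightarrow H^*(X')$ is an isomorphism. This follows from proper base change over each $T$. The boundedness condition is evident for all maps to which we apply this.

\subsection{} We need the following form of Smith's theorem.
\begin{lemma}\label{smith}
Let $n$ be a power of $p$ and let $\Z/n$ act on $\Fl^n$ by cyclic permutation. If $Z\subseteq\Fl^n$ is closed, stable, finite-dimensional and acyclic, then its fixed locus is acyclic.
\end{lemma}
\begin{proof}
Using a composition series it suffices to treat a group $C$ of order $p$. Let $d=\dim Z$ and let $T\subseteq Z$ be bounded, closed and stable. The action on $T\setminus T^C$ is free. Thus the equivariant cohomology $H^i_C(T,T^C)=H^i_c((T\setminus T^C)/C,\Fp)$ vanishes for $i>2d$. In the limit, for large $i$,
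$$H^i_C(Z)\cong H^i_C(Z^C)=\bigoplus_j H^{i-j}(C,\Fp)\otimes H^j(Z^C).$$
The Hochschild--Serre spectral sequences for the $T$ have finite terms and pass to the limit as well. They show that the left side is $H^i(C,\Fp)$. As $H^a(C,\Fp)$ has dimension $1$ for all $a\geq0$, the total dimension of $H^*(Z^C)$ is $1$.
\end{proof}

\section{Convolution and admissible sets}

By a \emph{lower set} we mean a finite subset of $\tW$ which is closed under going down in the Bruhat order. Products of lower sets are lower sets. For a lower set $Y$ let $X_Y=\{x\in\Fl\mid\inv(x,\Phi x)\in Y\}$. It is closed and finite-dimensional. For lower sets $Y_1,\dotsc,Y_r$ and $x_0,x_r\in\Fl$ we have the convolution fiber
$$C(Y_1,\dotsc,Y_r)=\{(x_1,\dotsc,x_{r-1})\mid \inv(x_{i-1},x_i)\in Y_i\text{ for }1\leq i\leq r\}.$$
It is non-empty if and only if $\inv(x_0,x_r)\in Y_1\dotsm Y_r$.

\begin{definition}
A lower set $A$ is \emph{good} if for every lower set $Y$ all non-empty fibers $C(Y,A)$ and $C(A,Y)$ are acyclic.
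\end{definition}

\begin{lemma}\label{good}
\begin{enumerate}
\item Let $A_1,\dotsc,A_r$ be good. Then their product is good, and the non-empty fibers $C(A_1,\dotsc,A_r)$ are acyclic.
\item The sets $\{y\mid y\leq w\}$ are good. Schubert varieties and the $\Fl^{\omega}$ are acyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
For good $A,A'$ the maps from $C(Y,A,A')$ to $C(YA,A')$ and to $C(Y,AA')$ have acyclic fibers. Hence $C(Y,AA')$ is acyclic if it is non-empty. The other side is symmetric, and (1) follows by induction.

A single element of length $0$ is good. Let $s$ be a simple affine reflection. On the projective line $\{z\mid\inv(z,x_2)\leq s\}$ the function $\inv(x_0,\cdot)$ has some value $y$ at one point and the value $ys>y$ elsewhere. So $C(Y,\{1,s\})$ is empty, a point or the whole line, and by symmetry $\{1,s\}$ is good. Now (1) gives the first claim of (2). It also shows that a Demazure resolution, which is an iterated $\mathbb{P}^1$-bundle, has acyclic fibers. Finally $\Fl^{\omega}$ is an increasing union of Schubert varieties.
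\end{proof}

\begin{lemma}\label{shift}
Let $Y'\subseteq Y$ be lower sets and let $A$ be good. There is an isomorphism
$$H^*(X_{YA},X_{Y'A})\cong H^*(X_{\sigma^{-1}(A)Y},X_{\sigma^{-1}(A)Y'})$$
which is compatible with restriction to good subsets of $A$.
\end{lemma}
\begin{proof}
Consider the pairs $(x,z)$ with $\inv(x,z)\in Y$ and $\inv(z,\Phi x)\in A$. Sending such a pair to $x$, resp.\ to $\Phi^{-1}z$, defines maps to $X_{YA}$, resp.\ to $X_{\sigma^{-1}(A)Y}$. Both have acyclic fibers and are compatible with shrinking $Y$ and $A$. Now use Section \ref{fibers} and the five lemma.
\end{proof}

For the rest of this section we assume:
\begin{equation}\label{simple}
G\text{ is adjoint and }G_L\text{ is simple.}
\end{equation}
Then $\Wa$ is the affine Weyl group of an irreducible reduced root system, and $\tW=\Lambda\rtimes W$ for a lattice $\Lambda$ between the coroot lattice and the coweight lattice. Let $\alpha_j$, $\varpi_j$ and $\varpi_j^{\vee}$ be the simple roots, the fundamental weights and the fundamental coweights. We write $\lambda\preceq\mu$ if $\mu-\lambda$ is a sum of positive coroots. For $w\in\tW$ let $\lambda_w$ be the dominant element with $w\in Wt^{\lambda_w}W$. Multiplying $w$ by elements of bounded length changes $\lambda_w$ by a bounded amount.

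\begin{lemma}\label{least}
For $x\in\tW$ and dominant $\mu\in\Lambda$, the set $x\Adm(\mu)$ has a least element for the Bruhat order.
\end{lemma}
\begin{proof}
This is a statement about the root system. We prove it using the corresponding adjoint group $H$ over $\mathbb{C}$, with maximal torus $T_H$. Let $\mathcal{F}$ be Kashiwara's flag scheme \cite{Ka}. It classifies $H$-bundles on $\mathbb{P}^1$ with a Borel reduction at $z=0$ and a trivialization on the formal neighborhood of $\infty$. The group $H((z^{-1}))$ and the loop rotation $\mathbb{G}_m$ act on it. The orbits of the opposite Iwahori subgroup $I^-$ are those of the points $y\in\tW_H$, and $y$ lies in the closure of $I^-m$ if and only if $y\geq m$.

Let $\mathcal{M}\rightarrow\mathbb{A}^1$ be the global Schubert variety for $\mu$ with Iwahori level at $0$. It is irreducible, proper over $\mathbb{A}^1$ and stable under $T_H\times\mathbb{G}_m$. Its fiber over $0$ is the union of the Schubert cells indexed by $\Adm(\mu)$, by \cite{Zhu1}, Theorem 3 or \cite{HR}, Theorem 6.12. A point of $\mathcal M$ over $a$ is a bundle trivialized outside $a$. So there is an equivariant map $f:\mathcal{M}\rightarrow\mathcal{F}$, which over $0$ is the usual inclusion.

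Let $I^-m$ be the orbit containing the image of the generic point under $x\circ f$. Then $xf(\mathcal{M})$ lies in its closure, so every element of $x\Adm(\mu)$ is $\geq m$. Choose $u\in\mathcal{M}(\mathbb{C})$ with $xf(u)\in I^-m$, and a cocharacter $\chi$ of $T_H\times\mathbb{G}_m$ contracting the pro-unipotent radical of $I^-$. It contracts the coefficients of negative powers of $z$, so it moves every $a\in\mathbb{A}^1$ to $0$. The same holds for $x^{-1}\chi x$. By properness, $u$ has a limit $u_0$ under $x^{-1}\chi x$. It lies over $0$ and satisfies $xf(u_0)=m$. Thus $m\in x\Adm(\mu)$.
\end{proof}

Let $W_K\subset\Wa$ be the finite subgroup corresponding to $K$, and let $A(\mu)=W_K\Adm(\mu)W_K$. We have $\sigma(A(\mu))=A(\sigma_0\mu)$.

\begin{prop}\label{adm}
There is a constant $c_1$, depending only on the root system, such that the following holds whenever all arguments of $A(\cdot)$ are dominant.
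\begin{enumerate}
\item $A(\mu)$ is good, and $A(\mu)A(\mu')=A(\mu+\mu')$.
\item $A(\mu')\subseteq A(\mu)$ for $\mu'\preceq\mu$, and the $A(\mu+2m\rho^{\vee})$, $m\geq 0$, exhaust $t^{\mu}\Wa$.
\item $A(\mu-\alpha_i^{\vee})\cap A(\mu-\alpha_j^{\vee})=A(\mu-\alpha_i^{\vee}-\alpha_j^{\vee})$ for $i\neq j$.
\item If $w\in A(\mu)\setminus A(\mu-\alpha_j^{\vee})$, then $\langle\varpi_j,\mu-\lambda_w\rangle\leq c_1$.
\end{enumerate}
\end{prop}
\begin{proof}
We first show that $A=\Adm(\mu)$ is good. Since $A^{-1}$ is again an admissible set, it suffices to consider $C(Y,A)$. Let $x$ be the relative position of the end points and let $m$ be the least element of $xA^{-1}$. Then $C(Y,A)$ is non-empty if and only if $m\in Y$. Assume this and use induction on $|Y|$. If $Y$ has a largest element, apply Lemma \ref{good}(2). Otherwise $Y=Y_1\cup Y_2$ for smaller lower sets. If $m$ lies in only one of them, the other contributes nothing. If it lies in both, then the fibers for $Y_1$, $Y_2$ and $Y_1\cap Y_2$ are acyclic, and we conclude by the Mayer--Vietoris sequence.

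By Lemma \ref{good}, $A(\mu)$ is good. The product formula follows from the equalities $\Adm(\mu)\Adm(\mu')=\Adm(\mu+\mu')$ and $A(\mu)=W_K\Adm(\mu)$ of \cite{He2}, Theorems 5.1 and 6.1.

For the other assertions we use Schremmer's description of admissible sets (\cite{Sch}, Section 4). There are elements $\gamma(u,v)$ of the coroot lattice for $u,v\in W$, given by weights in the quantum Bruhat graph, such that
$$ut^{\lambda}\in\Adm(\mu)\iff v^{-1}\lambda+\gamma(u,v)\preceq\mu\text{ for all }v\in W.$$
For $K=I$ this gives (2) and (3) at once. In the situation of (4) it gives a $v$ with $\langle\varpi_j,v^{-1}\lambda+\gamma(u,v)\rangle=\langle\varpi_j,\mu\rangle$, and $v^{-1}\lambda\preceq\lambda_w$. The general case follows, because $w\in A(\mu)$ if and only if the shortest element of $W_KwW_K$ lies in $\Adm(\mu)$.
\end{proof}

\section{Generic $\sigma$-conjugacy classes}

\begin{proof}[Proof of Theorem \ref{invisible}]
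We use the reduction method of Deligne and Lusztig, compare \cite{GH}, Section 2.5. Let $s$ be a simple affine reflection and $w'=sw\sigma(s)$. If $\ell(w')=\ell(w)$, there is for every $b$ an isomorphism $X_w(b)\cong X_{w'}(b)$ respecting bounded sets. In particular $[b_w]=[b_{w'}]$.

Let now $\ell(w')=\ell(w)-2$. For $x\in X_w(b)$ there is a unique $y$ with $\inv(x,y)=s$ and $\inv(y,\Phi x)=sw$. This defines a morphism
$$f:X_w(b)\rightarrow X_{sw}(b)\cup X_{w'}(b).$$
Given $y$ in the target, let $z$ be the unique point with $\inv(y,z)=w'$ on the projective line of type $\sigma(s)$ through $\Phi y$. Then $\Phi$ identifies $f^{-1}(y)$ with the complement of $\{z,\Phi y\}$ in this line. Over $X_{w'}(b)$ the two points coincide, so $Rf_!\Fp=0$ there. Over $X_{sw}(b)$ we obtain the complement of two disjoint sections of a $\mathbb{P}^1$-bundle, so $Rf_!\Fp=\Fp[-1]$ there. Hence
$$H^i_!(X_w(b))\cong H^{i-1}_!(X_{sw}(b)).$$
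As $f$ is surjective for every $b$, a class meets $IwI$ if and only if it meets $IswI$ or $Iw'I$. Since $w'<sw$, formula \eqref{generic} gives $[b_w]=[b_{sw}]$.

By \cite{HN1}, Theorem A, an element which is not of minimal length in its $\sigma$-conjugacy class in $\tW$ admits a step of the second kind after some steps of the first kind. By induction we may thus assume that $w$ has minimal length. Then $IwI$ lies in a single $\sigma$-conjugacy class (\cite{He1}, Theorem 3.5, and \cite{He3} for general $F$). So $X_w(b)$ is empty for $[b]\neq[b_w]$.
\end{proof}

\begin{lemma}\label{estimate}
Assume \eqref{simple}. There is a constant $c_2$, depending only on the root system, with the following properties.
\begin{enumerate}
\item If $\ell(w)\geq c_2$, there is a dominant $\lambda$ within distance $c_2$ of $\lambda_w$ such that all elements of $Wt^{\lambda}W$ are $\leq w$.
\item If $H^*_!(X_w(b))\neq0$, then $\langle\varpi_j,\lambda_w^{\diamond}-\nu_b\rangle\leq c_2$ for all $j$.
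\end{enumerate}
\end{lemma}
\begin{proof}
Proper standard parabolic subgroups of $\Wa$ are finite. Let $m$ exceed the lengths of all their elements. Then a reduced word of length $m$ contains every simple reflection. So an element of $\Wa$ of length $m^2$ lies above all of $W$. If $\ell(w)\geq2m^2$, write $w=uw'v$ with $u,v\in\Wa$ of length $m^2$ and with lengths adding up. Then $Ww'W$ lies below $w$, which proves (1).

In (2) we have $[b]=[b_w]$ by Theorem \ref{invisible}. As $\nu_b$ is dominant, we may assume that $w$ is long and take $\lambda$ as in (1). On the apartment $\sigma$ acts as $t^{\xi}u\sigma_0$ with $u\in W$. Here $\xi$ is bounded, because $\sigma$ preserves the base alcove. The element $y=t^{\lambda}u^{-1}\leq w$ satisfies $y\sigma=t^{\lambda+u^{-1}\xi}\sigma_0$. Its Newton point is therefore within bounded distance of $\lambda_w^{\diamond}$, and by \eqref{generic} it is dominated by $\nu_b$.
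\end{proof}

\section{Large coweights}

In this section we assume \eqref{simple} and write $X(\mu)=X_{A(\mu)}$. Let $c=c_1+c_2$, and let $e\geq2$ be an integer such that all $e\varpi_j^{\vee}$ lie in the coroot lattice.

Lemma \ref{estimate} only controls averages over $\sigma_0$-orbits. The next lemma passes from an orbit of simple coroots to a single one.

\begin{lemma}\label{step}
Let $\mu$ be dominant and let $O$ be a $\sigma_0$-orbit of nodes of the Dynkin diagram. Assume that $\langle\alpha_j,\mu\rangle\geq e$ and $\langle\varpi_j,\mu-\nu_b\rangle>c$ for all $j\in O$. Then $H^*(X(\mu),X(\mu-\alpha_j^{\vee}))=0$ for every $j\in O$.
\end{lemma}
\begin{proof}
For $\emptyset\neq J\subseteq O$, and dominant $\eta$ with $\langle\alpha_j,\eta\rangle\geq2$ for $j\in J$, let
$$H_J(\eta)=H^*\Bigl(X(\eta),\ \bigcup_{j\in J}X(\eta-\alpha_j^{\vee})\Bigr).$$
We show $H_J(\mu)=0$ by descending induction on $J$.

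Let $J=O$, and let $w\in A(\mu)$ lie in none of the $A(\mu-\alpha_j^{\vee})$ for $j\in O$. By Proposition \ref{adm}(4) we have $\langle\varpi_j,\lambda_w-\nu_b\rangle>c_2$ for all $j\in O$. As $\nu_b$ is $\sigma_0$-invariant, the same holds for $\lambda_w^{\diamond}$. Thus $H^*_!(X_w(b))=0$ by Lemma \ref{estimate}, and $H_O(\mu)=0$.

Now let $i\in O\setminus J$ and assume $H_{J\cup\{i\}}(\mu)=0$. By Proposition \ref{adm}(3) and the exact sequence of a triple, the restriction
$$r:H_J(\mu)\rightarrow H_J(\mu-\alpha_i^{\vee})$$
is an isomorphism. We claim that it is also zero. Write $\mu=\eta+e\varpi_i^{\vee}$, and let $Y=A(\eta)$ and $Y'=\bigcup_{j\in J}A(\eta-\alpha_j^{\vee})$. Lemma \ref{shift} and Proposition \ref{adm}(1) give isomorphisms $H_J(\eta+\lambda)\cong H_J(\eta+\sigma_0^{-1}\lambda)$ for dominant $\lambda$, compatible with lowering $\lambda$. Apply this repeatedly to the two dominant coweights $e\varpi_i^{\vee}-\alpha_i^{\vee}\preceq e\varpi_i^{\vee}$, until $i$ has been moved to some $j\in J$. It identifies $r$ with the restriction
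$$H_J(\eta+e\varpi_j^{\vee})\rightarrow H_J(\eta+e\varpi_j^{\vee}-\alpha_j^{\vee}).$$
This map is zero, because the total space of the second pair is contained in the subspace of the first pair.
\end{proof}

\begin{prop}\label{large}
There is a constant $N$, depending only on the root system, with the following property. Let $\mu$ be dominant. Assume that $\langle\varpi_j,\mu-\nu_b\rangle\geq N$ for all $j$, and that $\langle\alpha_j,\mu\rangle\geq N$ for all $j$ in some $\sigma_0$-orbit. Then $X(\mu)^{\omega}$ is acyclic for every $\omega$ compatible with $A(\mu)$.
\end{prop}
\begin{proof}
Write $2\rho^{\vee}$ as a sum of $h$ simple coroots. Let $r$ be the rank, $M=3h+e$ and $N=3^rM+c+1$. We call the numbers $\langle\alpha_j,\mu\rangle$ the coordinates of $\mu$. We change $\mu$ by one simple coroot at a time, in such a way that Lemma \ref{step} applies to the larger of the two coweights.

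We first make all coordinates at least $M$. Suppose that they are at least $3a$ on a proper non-empty union $U$ of orbits, where $a\geq M$. Choose orbits $O\subseteq U$ and $O'\not\subseteq U$ which are adjacent in the Dynkin diagram, and subtract each coroot of $O$ exactly $a$ times. The coordinates on $O$ stay at least $a$ throughout, the others do not decrease, and those on $O'$ grow by at least $a$. So they are now at least $a$ on $U\cup O'$. Starting with $3a=3^rM$ we finish in fewer than $r$ rounds. Each $\langle\varpi_j,\mu\rangle$ has dropped by at most $3^rM$.

Next we add the $h$ coroots of $2\rho^{\vee}$ one by one. All coordinates stay at least $e$, and at the end they are larger than before. So this can be repeated indefinitely. By Proposition \ref{adm}(2), the resulting varieties eventually contain every bounded subset of $\Fl^{\omega}$. Hence $H^*(X(\mu)^{\omega})=H^*(\Fl^{\omega})$, and we conclude by Lemma \ref{good}(2).
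\end{proof}

\section{Passage to a power of Frobenius}

We have $\Phi^n=b_n\sigma^n$ with $b_n=b\sigma(b)\dotsm\sigma^{n-1}(b)$. Everything above applies to $G$ over the unramified extension of $F$ of degree $n$, with the same constants. We denote the resulting varieties by $X_Y(\Phi^n)$. The Newton point of $b_n$ over this extension is $n\nu_b$.

\begin{prop}\label{descent}
Let $A$ be a good subset of one $\Wa$-coset and let $\omega$ be compatible with $A$. Let $n$ be a power of $p$ and $A_n=A\,\sigma(A)\dotsm\sigma^{n-1}(A)$. If $X_{A_n}(\Phi^n)^{\omega}$ is acyclic, then so is $X_A^{\omega}$.
\end{prop}
\begin{proof}
Let
$$Z=\{(x_i)_{i\in\Z/n}\mid x_i\in\Fl^{\omega}\text{ and }\inv(x_i,\Phi x_{i+1})\in A\text{ for all }i\}.$$
By compatibility, it is enough to impose $x_i\in\Fl^{\omega}$ for $i=0$. In terms of $y_i=\Phi^ix_i$ for $0\leq i\leq n$ the other conditions read $\inv(y_i,y_{i+1})\in\sigma^i(A)$ and $y_n=\Phi^ny_0$. Thus $(x_i)\mapsto x_0$ maps $Z$ onto $X_{A_n}(\Phi^n)^{\omega}$ with fibers $C(A,\sigma(A),\dotsc,\sigma^{n-1}(A))$. By Lemma \ref{good}, $Z$ is acyclic. It is also finite-dimensional. The fixed locus of the cyclic permutation is $X_A^{\omega}$, so Lemma \ref{smith} applies.
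\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By d\'evissage and \eqref{AS} it suffices to consider coefficients in $\Fp$. The fibers of $X_{A(\mu)}\rightarrow X(\mu,b)_K$ are flag varieties, so the two have the same cohomology.

We use two reductions throughout. Each $\Fl^{\omega}$ maps isomorphically to a component of the affine flag variety of the adjoint group, and for compatible $\omega$ this identifies the affine Deligne--Lusztig varieties (compare \cite{HZ}, Section 4). Products are treated by the K\"unneth formula. So we may assume that $G$ is adjoint and $F$-simple.

\noindent\emph{Case 1: $(\mu,b)$ is Hodge--Newton irreducible and $G_L$ is simple.}
For $A=A(\mu)$ we have $A_n=A(\mu_n)$ with $\mu_n=\sum_{i=0}^{n-1}\sigma_0^i\mu$, and $\mu_n-n\mu^{\diamond}$ is bounded independently of $n$. Hence $\langle\varpi_j,\mu_n-n\nu_b\rangle$ tends to infinity for every $j$. As $\mu^{\diamond}\neq0$, so does $\langle\alpha_j,\mu_n\rangle$ for all $j$ in some $\sigma_0$-orbit. If $\omega$ is compatible with $A$ for $\Phi$, it is compatible with $A_n$ for $\Phi^n$. For a large power $n$ of $p$, Proposition \ref{large} shows that $X_{A_n}(\Phi^n)^{\omega}$ is acyclic. By Proposition \ref{descent}, so is $X_A^{\omega}$.

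\noindent\emph{Case 2: $(\mu,b)$ is Hodge--Newton irreducible.}
Write $G_L=\prod_{i\in\Z/d}G_i$ with simple factors and $\sigma(G_{i+1})=G_i$, and accordingly $\mu=(\mu_i)$. A point of $X_{A(\mu)}$ is a tuple $(x_i)$ with $\inv(x_i,\Phi x_{i+1})\in A(\mu_i)$. As in the preceding proof, $(x_i)\mapsto x_0$ has acyclic fibers. Its image is the variety for $G_0$, $\Phi^d$ and $\mu'=\sum_{i=0}^{d-1}\sigma_0^i\mu_i$, and compatible components correspond bijectively. For these data the difference of the averaged coweight and the Newton point is the component of $d(\mu^{\diamond}-\nu_b)$ in $G_0$. So Case 1 applies. This proves (2), and also (1) for irreducible pairs.

\noindent\emph{Case 3: $(\mu,b)$ is not Hodge--Newton irreducible.}
We use induction on the rank, and may assume that $X$ is non-empty. Then $\mu^{\diamond}-\nu_b=\sum a_j\alpha_j^{\vee}$ with $a_j\geq0$ by \cite{He2}. Suppose that $a_j=0$ and $\langle\alpha_j,\nu_b\rangle>0$ for some $j$. By the Hodge--Newton decomposition (\cite{GHN}, Theorem 4.17), $X$ is a disjoint union of open and closed subschemes, each of which is a variety of the same kind for a proper Levi subgroup. So we conclude by induction.

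Otherwise $a_j=0$ implies $\langle\alpha_j,\nu_b\rangle=0$, and hence $0\leq\langle\alpha_j,\mu^{\diamond}\rangle=\sum_i a_i\langle\alpha_j,\alpha_i^{\vee}\rangle$. Thus $a_i=0$ for all neighbors $i$ of $j$. As $G$ is $F$-simple, all $a_j$ vanish, and $\mu=\nu_b=0$. In this case $X$ is discrete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iwahori}]
We may again assume \eqref{simple}. Let $A=\{w\mid w\leq x\}$. Every $\omega$ is compatible with $A$. By \eqref{generic} there is a $y\in A$ with Newton point $\nu_{b_x}\neq0$. Then $y^n\in A_n$, and $\lambda_{y^n}-n\nu_{b_x}$ is bounded. For large $n$, Lemma \ref{estimate}(1) gives a dominant $\lambda$ within bounded distance of $n\nu_{b_x}$ such that $Wt^{\lambda}W\subseteq A_n$.

Let $w$ be such that $X_w(b_n)$, formed with $\sigma^n$, has non-zero $H^*_!$. Then $\langle\varpi_j,\lambda_w\rangle\leq n\langle\varpi_j,\nu_b\rangle+c_2$ for all $j$, and $\lambda_w-\lambda$ lies in the coroot lattice. For large $n$ this forces $\lambda_w\preceq\lambda$, so $w\in A_n$. Therefore enlarging the lower set $A_n$ does not change the cohomology, and $H^*(X_{A_n}(\Phi^n)^{\omega})=H^*(\Fl^{\omega})$. Proposition \ref{descent} finishes the proof.
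\end{proof}

\section{Fundamental groups}

We use the following facts from \cite{SGA1}, Exp.~IX. Pullback along a proper surjection with geometrically connected fibers is fully faithful on finite \'etale covers. If the geometric fibers are moreover simply connected, it is an equivalence. By a cover of an ind-scheme we mean a compatible system of finite \'etale covers of its bounded closed subsets.

\begin{proof}[Proof of Theorem \ref{pi1}]
Every connected component is an increasing union of connected bounded closed subsets $T$. So it suffices to show that a cover $E$ is trivial on each such $T$.

Let $\Phi=b\sigma$ act on $L^h$ and let $V=\epsilon\Phi^{-1}$. After a central twist, $X(\mu,b)_K$ is the set of Dieudonn\'e lattices, that is, of lattices stable under $\Phi$ and $V$. For $GSp_h$ they are required to be self-dual up to a scalar. Such a lattice is the direct sum of its parts of slope $0$, of slope $1$ and of slopes in $(0,1)$, and the first two parts vary in a discrete set. We may therefore assume that all slopes lie in $(0,1)$. Then $\Phi$ and $V$ are topologically nilpotent, and every simple subquotient of a Dieudonn\'e lattice is $k$ with $\Phi=V=0$. This has three consequences.
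\begin{enumerate}
\item[a)] The Dieudonn\'e sublattices of colength $1$ of a Dieudonn\'e lattice $M$ form a non-empty projective space, that of the hyperplanes in $M/(\Phi M+VM)$.
\item[b)] Let $M'\subsetneq M$ be Dieudonn\'e lattices. The Dieudonn\'e sublattices of $M$ containing $M'$ with colength $1$ form a non-empty projective space, that of the lines in the socle of $M/M'$.
\item[c)] The variety of composition series of $M/M'$ is connected. This follows from b) by induction on the length.
\end{enumerate}

Fix a point $M_0$ of $T$. Let $Q_m$ be the variety of Dieudonn\'e sublattices of colength $m$ in $M_0$. By a) and b), the variety of nested pairs in $Q_m\times Q_{m+1}$ maps to both factors with projective spaces as fibers. As $Q_0$ is a point, all $Q_m$ are connected and simply connected. For large $n$ and $m=hn$, multiplication by $\epsilon^n$ maps $T$ into $Q_m$. For $GL_h$ we have $T\subseteq\epsilon^{-n}Q_m\subseteq X(\mu,b)_K$, and we are done.

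For $GSp_h$ we scale the alternating form so that the lattices in $T$ are self-dual. Let $Y_m$ be the ind-scheme of Dieudonn\'e lattices $M\subseteq M^{\vee}$ such that $M^{\vee}/M$ has length $2m$. We may regard $E=E_0$ as a cover of $Y_0$. The space of nested pairs $M\supset M'$ in $Y_m\times Y_{m+1}$ has projective spaces as fibers over $Y_m$, by a). The same is true over $Y_{m+1}$, by b) applied to $M'\subsetneq M'^{\vee}$. Indeed, a lattice generated by $M'$ and one element of $M'^{\vee}$ is contained in its dual, since the form is alternating. We obtain covers $E_m$ of $Y_m$ whose pullbacks to the spaces of nested pairs agree.

Let $m=hn$ as above. Let $\widetilde T$ be the variety of lattices $M\in T$ together with a composition series of $M/\epsilon^nM$. The pullback of $E_0$ to $\widetilde T$ is isomorphic to the pullback of $E_m$ under $M\mapsto\epsilon^nM$. This map factors through $Q_m\subseteq Y_m$, so the pullback is trivial. By c), the proper surjection $\widetilde T\rightarrow T$ has connected fibers. Hence $E$ is trivial on $T$.
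\end{proof}

\section{Applications}\label{secappl}

Let $F=\mathbb{Q}_p$ with $p>2$. Consider a Shimura variety of Hodge type with hyperspecial level at $p$ and sufficiently small level away from $p$. Let $S$ be the basic locus of its special fiber over $k$, and let $(\mu,b)$ be the associated local datum. By \cite{RZ}, Theorem 6.30 and \cite{Kim}, the perfection of $S$ is a finite disjoint union of quotients of $X(\mu,b)_K$ by torsion-free discrete cocompact subgroups of $J_b$. These are $p$-arithmetic subgroups of an inner form of the global group, and the quotient maps are \'etale torsors. Thus a connected component $S^{\circ}$ of $S$ has perfection $\Gamma\backslash X^{\circ}$, where $X^{\circ}$ is a connected component of $X(\mu,b)_K$ and $\Gamma$ is its stabilizer in one of these groups. The following corollary only uses this description. So it also holds at every parahoric level for which uniformization is known.

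\begin{kor}\label{basic}
For all $i$ and $m$ we have $H^i_{\text{\rm \'et}}(S^{\circ},\Z/p^m)\cong H^i(\Gamma,\Z/p^m)$. The subspace of $H^i(S^{\circ},\mathcal{O})$ on which Frobenius is bijective is $H^i(\Gamma,k)$. If $\mu$ is non-trivial in every $\mathbb{Q}_p$-simple factor of the adjoint group, these are the cohomology groups of $\Gamma\backslash\mathcal{B}$, where $\mathcal{B}$ is the reduced Bruhat--Tits building of $J_b$.
\end{kor}
\begin{proof}
The first two claims follow from Theorem \ref{main}(1), the Hochschild--Serre spectral sequence and \eqref{AS}. Under the last hypothesis $(\mu,b)$ is Hodge--Newton irreducible. The group $\Gamma$ lies in the kernel of $J_b\rightarrow\tW/\Wa$, which acts properly on the contractible space $\mathcal{B}$. As $\Gamma$ is discrete and torsion-free, it acts freely.
\end{proof}

In the last case, Theorem \ref{main}(2) shows that $\Gamma$ is cocompact in this kernel, so $\Gamma\backslash\mathcal{B}$ is a finite complex.

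Now let $S$ be the supersingular locus in the moduli space of principally polarized abelian varieties of dimension $g$ with a full level structure of level at least $3$ and prime to $p$. Then $\Gamma$ is a $p$-arithmetic subgroup of the unitary group of a definite hermitian form of rank $g$ over the quaternion algebra ramified at $p$ and $\infty$. The building has dimension $\lfloor g/2\rfloor$, whereas $S$ has dimension $\lfloor g^2/4\rfloor$.

\begin{kor}
The \'etale fundamental group of a connected component $S^{\circ}$ of the supersingular locus is the profinite completion of $\Gamma$. For $i>g/2$ we have $H^i_{\text{\rm \'et}}(S,\Z/p^m)=0$, and Frobenius is nilpotent on $H^i(S,\mathcal{O}_S)$.
\end{kor}
\begin{proof}
Finite \'etale covers of $S^{\circ}$ correspond to $\Gamma$-equivariant finite \'etale covers of $X^{\circ}$. By Theorem \ref{pi1} these correspond to finite $\Gamma$-sets. The second assertion follows from Corollary \ref{basic}.
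\end{proof}

\end{document}
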